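\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\n}{\mathfrak n}
\newcommand{\W}{\mathcal W}\newcommand{\Y}{\mathcal Y}\newcommand{\cO}{\mathcal O}
\newcommand{\D}{\mathcal D}\newcommand{\V}{\mathbb V}\newcommand{\LL}{\mathbb L}
\newcommand{\KL}{\mathrm{KL}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}\newcommand{\one}{\mathbf 1}

\title{The Kazhdan--Lusztig category of $\W$-algebras at non-critical levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

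\begin{document}

\begin{abstract}
Let $\g$ be any simple Lie algebra, $f\in\g$ any nilpotent element and $\kappa$ any non-critical level. We prove that quantum Hamiltonian reduction is a braided tensor functor on the Kazhdan--Lusztig category of $V^\kappa(\g)$ and that it commutes with contragredients. We give a necessary and sufficient condition for it to be an equivalence onto the Kazhdan--Lusztig category of $\W^\kappa(\g,f)$. The condition holds unless $\kappa+h^\vee$ lies in an explicit discrete set of positive rational numbers.
\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a simple Lie algebra with dual Coxeter number $h^\vee$, and let $\kappa\neq-h^\vee$. The finitely generated grading-restricted modules over the affine vertex algebra $V^\kappa(\g)$ form the Kazhdan--Lusztig category $\KL^\kappa(\g)$. It is a braided tensor category. For $\kappa+h^\vee\notin\Q_{\geq0}$ this goes back to Kazhdan and Lusztig \cite{KL}, who related it to the quantum group, and in general it follows from a theorem of Huang \cite{H}. At rational levels it is usually not semisimple.

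A nilpotent element $f$, with its Dynkin grading, defines the $\W$-algebra $\W^\kappa(\g,f)$ and the reduction functor $H_f$. Let $\KL_f^\kappa(\g)$ be the category of $C_1$-cofinite $\W^\kappa(\g,f)$-modules that are subquotients of some $H_f(M)$ with $M\in\KL^\kappa(\g)$. Write $L(\nu)$ for the simple $\g$-module of highest weight $\nu\in P_+$, $\V_\nu$ for the Weyl module, and $X'$ for the contragredient of $X$. Complete $f$ to an $\mathfrak{sl}_2$-triple and put
\[
\Sigma(\g,f)=\left\{\frac{(\nu,\nu+2\rho)}{m}\ \middle|\
\begin{array}{l}\nu\in P_+,\ m\in\Z_{>0},\ L(\nu)\text{ contains the simple}\\
\mathfrak{sl}_2\text{-module of dimension }m+1\end{array}\right\}.
\]
This set consists of positive rational numbers, and it meets every bounded interval in a finite set.

\begin{theorem}[Theorems \ref{thm:tensor}, \ref{thm:dual} and \ref{thm:main}]\label{intro}
Let $\g$ be simple, $f$ nilpotent and $\kappa\neq-h^\vee$.
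\begin{enumerate}
\item $H_f$ is a braided tensor functor on $\KL^\kappa(\g)$. In particular, $H_f(M)\boxtimes H_f(N)\simeq H_f(M\boxtimes N)$.
\item There are natural isomorphisms $H_f(M')\simeq H_f(M)'$.
\item $H_f\colon\KL^\kappa(\g)\to\KL^\kappa_f(\g)$ is an equivalence if and only if
\begin{equation}\label{star}
\Hom\bigl(H_f(\V_\nu),\W^\kappa(\g,f)'\bigr)=0\quad\text{for all }\nu\in P_+\setminus\{0\}.
\end{equation}
It is then a braided tensor equivalence and sends simple modules to simple modules.
\item Condition \eqref{star} holds whenever $\kappa+h^\vee\notin\Sigma(\g,f)$.
\end{enumerate}
\end{theorem}

Creutzig, Dhillon and Nakatsuka \cite{CDN} obtained the equivalence for simply-laced $\g$ at irrational levels, using coset realizations. Arakawa and Li \cite{AL} proved it for all $\g$ when $f$ is principal and $\kappa$ is irrational, as conjectured in \cite{AFO}. At rational levels there are results for exceptional simple $\W$-algebras \cite{ACF,AE} and for $\mathfrak{sl}_2$ \cite{MY,X}. The model for such statements is Losev's tensor functor on Harish-Chandra bimodules \cite{Lo2}. Theorem \ref{intro} removes the restrictions on $\g$ and $f$. It also covers all negative rational values of $\kappa+h^\vee$ and all positive ones outside a discrete set.

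\begin{corollary}
If $\kappa+h^\vee\notin\Q_{\geq0}$, then $\KL^\kappa_f(\g)\simeq\KL^\kappa(\g)$ as braided tensor categories for every $\g$ and $f$. Thus $\KL^\kappa_f(\g)$ is rigid, and equivalent to the category of finite-dimensional modules over the quantum group, whenever $\KL^\kappa(\g)$ is.
\end{corollary}

Part (2) has the following consequence for the simple affine vertex algebra $L_\kappa(\g)$.

\begin{corollary}[Corollary \ref{cor:KW}]
For $\kappa\neq-h^\vee$, the vertex algebra $H_f(L_\kappa(\g))$ is zero or simple.
\end{corollary}

This was conjectured by Kac, Roan and Wakimoto \cite{KRW,KW2}; see \cite{A1,A3} for known cases and \cite{SYZ} for a recent use. We understand that Dhillon and F\ae rgeman have announced work on this conjecture, and we claim no priority for the corollary.

Some exceptional levels are unavoidable, since $H_f$ is not faithful when $f\neq0$ and $\kappa\in\Z_{\geq0}$. At each level in $\Sigma(\g,f)-h^\vee$, condition \eqref{star} is a finite linear-algebra problem. We solve it explicitly only for minimal $f$ (Example \ref{ex}). For $\mathfrak{sl}_2$ it fails at every one of these levels.

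Our proof uses neither semisimplicity nor rigidity. The fusion product of two Weyl modules is free over the negative modes, by an argument of \cite{KL}. Its reduction is then as large as the bound of \cite{Mi,H} on $C_1$-quotients allows, and this gives (1). For (2) we show that the radical of a natural pairing is an ideal of Arakawa's equivariant $\W$-algebra, which is simple. Parts (1) and (2) reduce full faithfulness to \eqref{star}, and (4) comes from the fact that $L_{-1}$ acts on the $C_1$-quotient of $H_f(\V_\nu)$ as a multiple of $f$. Three of our tools appear for principal $f$ in \cite{AL}: the map to Whittaker coinvariants, the finiteness argument for associativity, and the simplicity of the equivariant $\W$-algebra. The last is also used in \cite{CDN}.

\section{Affine vertex algebras and $\W$-algebras}

For a conformal vertex algebra $A$ graded by $\frac12\Z_{\geq0}$, let $\cO(A)$ be the category of $A$-modules $X=\bigoplus_rX_r$ whose generalized $L_0$-eigenspaces $X_r$ are finite-dimensional, with weights in finitely many sets $r_i+\frac12\Z_{\geq0}$. It is abelian and closed under contragredients, where $(-1)^{L_0}$ is read as $e^{\pi iL_0}$. Put $A_+=\bigoplus_{r>0}A_r$ and $C_1(X)=(A_+)_{(-1)}X$. We write $\ch X=\sum_r(\dim X_r)q^r$, and $X^\gamma$ for the twist of $X$ by an automorphism $\gamma$.

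\subsection{Affine vertex algebras}
Let $G$ be the simply connected group of $\g$. Normalize the form by $(\theta,\theta)=2$ for the highest root $\theta$, and set
\[
\ell=\kappa+h^\vee\neq0,\qquad V=V^\kappa(\g),\qquad \n=t^{-1}\g[t^{-1}].
\]
The currents are denoted by $J^a$, $a\in\g$. The Weyl module $\V_\lambda$ has lowest weight $h_\lambda=(\lambda,\lambda+2\rho)/2\ell$ and simple quotient $\LL_\lambda$. The category $\KL=\KL^\kappa(\g)$ consists of the finitely generated, or equivalently $C_1$-cofinite, objects of $\cO(V)$. An \emph{ind-object} is a union of submodules in $\KL$. Every object of $\cO(V)$ is an ind-object.

A \emph{Weyl flag} is a finite filtration whose quotients are Weyl modules. A module $P\in\cO(V)$ has one if and only if it is a graded free $U(\n)$-module of finite rank $d_P$. Each $M\in\KL$ is a quotient of a module induced from a finite-dimensional graded $\g[t]$-module, and this induced module has a Weyl flag. Hence every ind-object has a presentation by direct sums of modules with Weyl flags.

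\subsection{$\W$-algebras}
Fix a triple $(e,2x,f)$, and let $\g=\bigoplus_{j\in\frac12\Z}\g_j$ be the eigenspace decomposition for $\operatorname{ad}x$. Let $\g^\natural$ be the centralizer of the triple, with Cartan subalgebra $\h^\natural$. Choose a Cartan subalgebra $\h\supset\h^\natural+\C x$ of $\g$ and positive roots such that $x$ is dominant.

The BRST complex \cite{KRW,KW} is $C(M)=M\otimes F$. The vertex superalgebra $F$ is generated by ghosts $b_\alpha,c^\alpha$, indexed by a homogeneous basis $e_\alpha$ of $\g_{>0}$, and by neutral fields $\Phi_\alpha$ for $e_\alpha\in\g_{1/2}$. Let $F_+$ be the span of the images of the negative modes $X_{(-n)}$, $n\geq1$, of these generators, so that $F=\C\one\oplus F_+$. We fix signs so that the differential satisfies
\begin{equation}\label{eq:db}
db_\alpha\in J^{e_\alpha}-(f,e_\alpha)\one+F_+ .
\end{equation}
The cohomology of an ind-object is concentrated in degree zero \cite[\S4]{A2}. Hence $H=H_f=H^0(C(-))$ is exact and commutes with direct sums and with sums of submodules. Put $\W=H(V)$.

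The \emph{charge} on $C(M)$ is the eigenvalue of $x$ on $M$, extended by giving $b_\alpha,c^\alpha,\Phi_\alpha$ the charges $j,-j,0$ for $e_\alpha\in\g_j$. The conformal weight on $C(M)$ is the standard weight minus the charge. The standard weight is the Sugawara weight on $M$, with $b,c,\Phi$ of weights $1,0,\frac12$. The operator $L_{-1}$ is the sum of the Sugawara operator and the translation operator of $F$.

Let $C^-\subset C(V)$ be the subalgebra generated by the $c^\alpha$, the $\Phi_\alpha$ and the ghost-corrected currents $\widehat J^a$ with $a\in\g_{\leq0}$. All these generators have positive weight. The space $C^-(\lambda)=C^-\cdot L(\lambda)$ is a subcomplex of $C(\V_\lambda)$ with weights bounded below, and $C^-(\lambda)=L(\lambda)\oplus C_1(C^-(\lambda))$. The following is established in the proofs of \cite[Theorems 4.1 and 6.2]{KW}; see also \cite[Proposition 4.1]{CDN}.

\begin{proposition}\label{prop:PBW}
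The algebra $\W$ is freely generated by fields indexed by a basis of $\g^f$, where $\g^f\cap\g_{-j}$ gives fields of weight $1+j$. Each $x$-homogeneous $u\in L(\lambda)$ has a cocycle lift $\tilde u\in u+C_1(C^-(\lambda))$ of the same weight. As $u$ runs through a homogeneous basis, the PBW monomials in the negative modes of the generators of $\W$, applied to the $\tilde u$, form a basis of $H(\V_\lambda)$.
\end{proposition}

If $L(\lambda)_j$ is the $j$-eigenspace of $x$, we obtain
\begin{equation}\label{eq:char}
\ch H(\V_\lambda)=\ch\W\cdot\sum_j\dim L(\lambda)_j\,q^{h_\lambda-j}.
\end{equation}

The stabilizer $\Gamma\subset\operatorname{Aut}\g$ of the triple is reductive. It acts on $C(V)$ and $\W$, and $H(M^\gamma)\simeq H(M)^\gamma$ for $\gamma\in\Gamma$. Put $\g_\Z=\bigoplus_{j\in\Z}\g_j$. Let $\vartheta$ be a Chevalley involution with $\vartheta|_\h=-1$, and let $\mathfrak l$ be the centralizer of $\h^\natural$ in $\g_\Z$. The triples $(e,2x,f)$ and $(\vartheta f,2x,\vartheta e)$ in $\mathfrak l$ have the same neutral element, so they are conjugate under the connected group of $\mathfrak l$. The second is also conjugate to $\vartheta(e,2x,f)$. Hence some element $l$ of this group satisfies
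\[
\sigma:=\operatorname{Ad}(l)\,\vartheta\in\Gamma .
\]
We have $\sigma|_{\h^\natural}=-1$ and $\LL_\lambda'\simeq\LL_\lambda^\sigma$.

\begin{lemma}\label{lem:char}
Let $M\in\cO(V)$ and $r\in\C$.
\begin{enumerate}
\item $H(M)\in\cO(\W)$, and $M$ has a finite filtration in which each quotient $N$ is simple or satisfies $H(N)_r=H(N')_r=0$.
\item $\dim H(M')_r=\dim H(M)_r$.
\item $H(V')_r\simeq\W_r$ as $\Gamma$-modules.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the $\nu$ for which $h_\nu$ is a weight of $M$. If $\operatorname{Re}(1/\ell)\leq0$, there are finitely many. Otherwise $\operatorname{Re}h_\nu-(\nu,x)$ tends to infinity with $\nu$. By \eqref{eq:char}, there is an $R$ such that $H(\V_\nu)_r=0$ for all these $\nu$ with $\operatorname{Re}h_\nu>R$. Induction on $\dim\bigoplus_{\operatorname{Re}s\leq R}M_s$ gives a finite filtration in which each quotient $N$ is simple or has only weights of real part $>R$. In the latter case $N$ and $N'$ are unions of finite extensions of quotients of such $\V_\nu$. This proves (1), together with the formula
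\[
\dim H(M)_r=\sum_\nu[M:\LL_\nu]\dim H(\LL_\nu)_r .
\]
Since $H(\LL_\nu')\simeq H(\LL_\nu)^\sigma$, (2) follows.

The same argument applies to $\operatorname{Aut}\g$-equivariant modules. It shows that the $\Gamma$-module $H(M)_r$ depends only on the equivariant composition multiplicities of $M$, and hence only on the $\operatorname{Aut}\g$-modules $M_s$. As $V\simeq S(\n)$ is self-dual in each degree, (3) follows.
\end{proof}

\subsection{Equivariant $\W$-algebras}
Let $\D$ be the algebra of chiral differential operators on $G$ at level $\kappa$ \cite{AG}. It is a $\Z_{\geq0}$-graded vertex algebra containing $V$ as a graded subalgebra. As a $V$-module it is induced from the functions on $G[\![t]\!]$. It is therefore an ind-object, and it contains every $\V_\lambda$.

\begin{theorem}[{\cite[\S6]{A4}}]\label{thm:simple}
The vertex algebra $H(\D)$ is simple for every $\kappa$ and $f$.
\end{theorem}

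\subsection{Finite $\W$-algebras}
The next two results are used only in Lemma \ref{lem:selfdual}. Zhu algebras are those for untwisted modules, whose simple modules are the top spaces of the simple lower-bounded modules. Let $Q$ be the centralizer of the triple in the connected subgroup of $G$ with Lie algebra $\g_\Z$.

\begin{theorem}[{\cite[Theorems A--D]{Ge}}]\label{thm:zhu}
The Zhu algebra of $C(V)$ is $U(\g_\Z)\otimes\mathrm{Cl}$. Here $a\in\g_\Z$ is the class of $J^a-\kappa(x,a)\one$, and $\mathrm{Cl}$ is the Clifford algebra of the ghosts of integral weight. With the induced differential, this is the BRST complex of the finite $\W$-algebra $U(\g_\Z,f)$. Its cohomology $U(\g_\Z,f)$ is the Zhu algebra of $\W$.
\end{theorem}

For an ideal $I\subset U(\g_\Z)$, put $I_\dagger=H^0(I\otimes\mathrm{Cl})\subset U(\g_\Z,f)$. This agrees with Losev's definition, by \cite[\S3.5]{Lo2} and \cite[\S3]{A3}.

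\begin{theorem}[{\cite[Theorem 1.2.2]{Lo1}, \cite[Theorem 1.2.2]{Lo2}}]\label{thm:losev}
Let $J\subset U(\g_\Z,f)$ be a primitive ideal of finite codimension. Its $Q$-orbit is finite, and $\bigcap_{\gamma\in Q}\gamma J=I_\dagger$ for some primitive ideal $I\subset U(\g_\Z)$.
\end{theorem}

\section{Braided tensor categories}

\subsection{Intertwining operators}
We use the logarithmic intertwining operators of \cite{HLZ} and write $I\binom{Z}{X\,Y}$ for the space of those of a given type. The coefficients of $\Y$ span a submodule $\langle\Y\rangle$ of the target. For $X,Y\in\cO(A)$, skew-symmetry and adjunction \cite[Part II]{HLZ} and Li's description of vacuum-like vectors \cite{Li1} give natural isomorphisms
\begin{equation}\label{eq:adj}
I\binom{A'}{X\ Y}\simeq\Hom_A(X,Y'),\qquad \Hom_A(X,A')\simeq(X_0/L_1X_1)^*.
\end{equation}

\begin{lemma}\label{lem:ward}
Let $A$ be a vertex superalgebra graded by $\frac12\Z_{\geq0}$, with $A_0=\C\one$. Let $X_1,X_2$ be lower-bounded graded modules with $X_i=U_i+C_1(X_i)$ for graded subspaces $U_i$. Let $\Y$ be a map from $X_1\otimes X_2$ to series with coefficients in a module $X_3$, satisfying lower truncation and the Jacobi identity. Suppose that $\psi\in X_3^*$ and $\eta\in A_+^*$ satisfy
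\[
\psi(a_{(-n)}w)=\delta_{n,1}\,\eta(a)\psi(w)\qquad(a\in A_+,\ n\geq1,\ w\in X_3).
\]
Then each $\psi\Y(u,z)v$ is a linear combination of the series $\psi\Y(u_1,z)u_2$ with $u_i\in U_i$. The coefficients lie in $\C[z^{-1}]$ and depend only on $u,v,\eta$.
\end{lemma}
\begin{proof}
With signs determined by parity, the Jacobi identity gives
\begin{align*}
\psi\Y(a_{(-1)}u,z)v&=\eta(a)\psi\Y(u,z)v\pm\sum_{i\geq0}z^{-1-i}\psi\Y(u,z)a_{(i)}v,\\
\pm\psi\Y(u,z)a_{(-1)}v&=\eta(a)\psi\Y(u,z)v-\sum_{i\geq0}(-1)^iz^{-1-i}\psi\Y(a_{(i)}u,z)v.
\end{align*}
On the right, the sum of the weights of the two arguments is strictly smaller. The assertion follows by induction.
\end{proof}

\subsection{$C_1$-cofinite modules}
Let $A$ be $V$ or $\W$, and let $X$ be a lower-bounded generalized module. For Li's filtration, $\operatorname{gr}X$ is generated over $\operatorname{gr}A$ by a lift of $X/C_1(X)$ \cite{Li2}. Hence, coefficientwise,
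\begin{equation}\label{eq:bound}
\ch X\leq\ch A\cdot\ch(X/C_1(X)).
\end{equation}
We recall the proof of the following bound.

\begin{lemma}[\cite{Mi,H}]\label{lem:miyamoto}
Let $X_1,X_2\in\cO(A)$ have $C_1$-codimensions $d_1,d_2<\infty$. If $\Y$ is an intertwining operator from $X_1\otimes X_2$ to a lower-bounded generalized module, then $\langle\Y\rangle$ has $C_1$-codimension at most $d_1d_2$.
\end{lemma}
\begin{proof}
Choose homogeneous lifts $u_i,v_j$ of bases of the two $C_1$-quotients. Send $\psi$ in the graded dual of $\langle\Y\rangle/C_1\langle\Y\rangle$ to the vector $(\psi\Y(u_i,z)v_j)_{i,j}$. Its entries are finite sums of terms $z^s(\log z)^k$. By Lemma \ref{lem:ward}, this map is injective. By the same lemma and the $L_{-1}$-derivative property, its image consists of solutions of one first-order linear differential system of size $d_1d_2$.
\end{proof}

\begin{theorem}[{\cite[Theorem 1.2]{H}}]\label{thm:huang}
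The $C_1$-cofinite modules over a vertex operator algebra form a braided tensor category in the sense of \cite{HLZ}. In particular, products and iterates of intertwining operators among them converge and satisfy associativity.
\end{theorem}

We need this theorem only for $V$. Let $\Y_{M,N}\in I\binom{M\boxtimes N}{M\ N}$ be the universal intertwining operator. By Lemma \ref{lem:miyamoto}, $M\boxtimes N$ represents $I\binom{-}{M\,N}$ on all of $\cO(V)$.

\subsection{Weyl flags}
For $\ell\notin\Q_{\geq0}$, the next proposition is due to Kazhdan and Lusztig \cite{KL}. Their method works for all $\ell\neq0$.

\begin{proposition}\label{prop:flag}
If $P_1,P_2$ have Weyl flags, then so does $P_1\boxtimes P_2$, and its rank is $d=d_{P_1}d_{P_2}$.
\end{proposition}
\begin{proof}
Let $\mathfrak a=\g\otimes\C[t^{\pm1},(t-1)^{-1}]$, and let $\mathfrak a_n$ be the subspace of elements vanishing to order at least $n$ at $\infty$. Put $s=t^{-1}$. For $N\in\cO(V)$, elements of $I\binom{N'}{P_1\,P_2}$ correspond to $\mathfrak a$-invariant trilinear forms on $P_1\otimes P_2\otimes N$, with the modules inserted at $1,0,\infty$; see \cite[Part III, Proposition 4.8]{HLZ} and \cite[Theorem 9.3.3]{FBZ}.

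Let $Z^n\subset(P_1\otimes P_2)^*$ be the subspace killed by all products of $n$ elements of $\mathfrak a_1$, and let $Z=\bigcup_nZ^n$. An element of $\mathfrak a$ with a pole of order at most $k$ at $\infty$ maps $Z^n$ into $Z^{n+k}$. This follows by induction, since bracketing with $\mathfrak a_1$ lowers the pole order. As $\g$ is perfect, $\mathfrak a_n$ kills $Z^n$. By the residue theorem, $Z$ is thus a smooth module of level $\kappa$ over the affine Lie algebra at $\infty$. The invariant forms above are exactly the module maps $N\to Z$.

The subalgebra $\mathfrak a_1$ is complementary to $\g[\![t-1]\!]\oplus\g[\![t]\!]$ in $\g(\!(t-1)\!)\oplus\g(\!(t)\!)$. By the PBW theorem for Weyl modules, and then along the flags, $P_1\otimes P_2$ is free of rank $d$ over $U(\mathfrak a_1)$. Since $\mathfrak a_1/\mathfrak a_n\simeq s\g[s]/s^n\g[s]$, we obtain
\[
\dim Z^n=d\cdot\dim U(s\g[s])/\mathfrak m^n,
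\]
where $\mathfrak m$ is the augmentation ideal. The operator $L_0$ preserves each $Z^n$, so $Z$ is the sum of its generalized eigenspaces. A graded projection $Z\to Z^1$ defines a graded $s\g[s]$-map from $Z$ to the coinduced module $U(s\g[s])'\otimes Z^1$. This map is injective because it is injective on $Z^1$. It is surjective by the dimension formula. Hence $Z\in\cO(V)$, the module $Z'$ is free of rank $d$ over $U(\n)$, and $Z'\simeq P_1\boxtimes P_2$.
\end{proof}

\section{Reduction of tensor products}

\subsection{$C_1$-cofiniteness}
Let $\chi$ be the character of $\n$ given by $\chi(at^{-n})=\delta_{n,1}(f,a)$. For an ind-object $M$, put
\[
M_\chi=M/\operatorname{span}\{(y-\chi(y))m\mid y\in\n,\ m\in M\}.
\]
This space is graded by $L_0-x$, and $(\V_\lambda)_\chi=L(\lambda)$. The projections $M\to M_\chi$ and $F\to F/F_+=\C$ define a weight-preserving surjection
\[
\varepsilon_M\colon C(M)\to M_\chi .
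\]
Its kernel is spanned by the $X_{(-n)}w$ with $n\geq1$ and $X$ one of the generators $J^a-(f,a)\one$, $b_\alpha$, $c^\alpha$, $\Phi_\alpha$. In particular, $\varepsilon_V\colon C(V)\to\C$ vanishes on vectors of non-zero weight.

\begin{proposition}\label{prop:eps}
Let $M$ be an ind-object.
\begin{enumerate}
\item $\varepsilon_M(a_{(-n)}w)=\delta_{n,1}\varepsilon_V(a)\varepsilon_M(w)$ for $a\in C(V)$, $w\in C(M)$ and $n\geq1$.
\item $\varepsilon_M$ induces an isomorphism $H(M)/C_1(H(M))\simeq M_\chi$.
\item For $M=\V_\lambda$ we have $\varepsilon_ML_{-1}=\ell^{-1}f\,\varepsilon_M$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The case $a=\one$ is clear. Let $a=X_{(-m)}a'$ with $X$ a generator and $m\geq1$. Then $a_{(-n)}$ is a linear combination of the operators $X_{(-m-i)}a'_{(-n+i)}$ and $a'_{(-m-n-i)}X_{(i)}$ with $i\geq0$. Both have image in $\ker\varepsilon_M$, the second by induction on the length of the monomial $a$.

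(2) The part of $C(M)$ of degree $-1$ is spanned by vectors $(b_\alpha)_{(-n)}w$ with $n\geq1$. By (1) and \eqref{eq:db}, $\varepsilon_M$ kills their differentials. By (1) again, $\varepsilon_M$ induces a natural map $H(M)/C_1(H(M))\to M_\chi$. For $M=\V_\lambda$, the $\tilde u$ span the source and $\varepsilon_M(\tilde u)=u$, so the map is bijective. Both functors are right exact and commute with direct sums, and $M\mapsto M_\chi$ is exact on modules with Weyl flags. A diagram chase gives bijectivity for these modules, and a presentation gives it in general.

(3) The kernel of $\varepsilon_M$ is stable under $L_{-1}$ and is complementary to $L(\lambda)$. For $u\in L(\lambda)$ and dual bases $a_i,a^i$ of $\g$, the Sugawara formula gives $L_{-1}u=\ell^{-1}\sum_i(a_it^{-1})a^iu$. The image of this vector is $\ell^{-1}\sum_i(f,a_i)a^iu=\ell^{-1}fu$.
\end{proof}

Thus $H(M)$ is $C_1$-cofinite for $M\in\KL$. If $P$ has a Weyl flag, then \eqref{eq:char} gives
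\begin{equation}\label{eq:free}
\ch H(P)=\ch\W\cdot\ch P_\chi,\qquad\dim P_\chi=d_P .
\end{equation}

\subsection{Reduction of intertwining operators}
Let $\Y$ be an intertwining operator of $V$-modules, and let $Y_F$ be the vertex operator of $F$. Then $\widetilde\Y=\Y\otimes Y_F$ is an intertwining operator of $C(V)$-modules, and hence is compatible with $d$. It induces an intertwining operator $H(\Y)$ of $\W$-modules; see \cite[Proposition 4.3]{CDN}. This construction is natural, takes module actions to module actions, and commutes with skew-symmetry.

\begin{lemma}\label{lem:assoc}
Suppose that intertwining operators among objects of $\KL$ satisfy
\[
\Y_1(u_1,z_1)\Y_2(u_2,z_2)u_3=\Y^1(\Y^2(u_1,z_1-z_2)u_2,z_2)u_3
\]
for $|z_1|>|z_2|>|z_1-z_2|>0$, with the usual choice of branches. Then the corresponding product and iterate of their reductions converge absolutely and are equal.
\end{lemma}
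\begin{proof}
Let $P$ be the target. Extend a homogeneous functional on $H(P)$ to a functional $\psi$ on $C(P)$ which has the same weight and kills coboundaries. Represent the three inputs by cocycles. Each is a finite sum of pure tensors of definite charge. The operators $\widetilde\Y$ preserve the total charge. For fixed charge, $\psi$ is supported in one standard weight space, which is finite-dimensional. So only finitely many elements of $P'\otimes F'$ contribute.

Each of the two series is therefore a finite sum of products of an affine correlation function with a correlation function of $F$. The latter are rational functions, the same for products and iterates. Both assertions now follow from the affine case.
\end{proof}

\begin{proposition}\label{prop:surj}
If $M,N\in\KL$, $P\in\cO(V)$ and $\Y\in I\binom{P}{M\,N}$, then $\langle H(\Y)\rangle=H(\langle\Y\rangle)$.
\end{proposition}
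\begin{proof}
We may assume that $P=\langle\Y\rangle$. By pulling back, we may also assume that $M$ and $N$ have Weyl flags. Let $M_1$ be a step in the flag of $M$, and let $P_1$ be the span of the coefficients of $\Y$ on $M_1\otimes N$. By exactness of $H$, it suffices to prove the assertion for the induced operators of types $\binom{P_1}{M_1\,N}$ and $\binom{P/P_1}{M/M_1\ N}$. Arguing likewise for $N$, we reduce to $M=\V_\lambda$ and $N=\V_\mu$.

Suppose that $\langle H(\Y)\rangle\neq H(P)$. The quotient has a non-zero $C_1$-quotient. By Proposition \ref{prop:eps}(2), there is then a non-zero $\psi\in P_\chi^*$ with
\[
\psi\varepsilon_P\widetilde\Y(\tilde u,z)\tilde v=0\qquad(u\in L(\lambda),\ v\in L(\mu)).
\]
Apply Lemma \ref{lem:ward} to $A=C^-$, the modules $C^-(\lambda)$ and $C^-(\mu)$, the subspaces spanned by the cocycle lifts, and $\eta=0$. Its hypothesis holds by Proposition \ref{prop:eps}(1). We find that $\psi\varepsilon_P\widetilde\Y$ vanishes on $C^-(\lambda)\otimes C^-(\mu)$.

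In particular, regarding $\psi$ as a functional on $P$, we see that $\psi\Y$ vanishes on $L(\lambda)\otimes L(\mu)$. Apply Lemma \ref{lem:ward} again, now with $A=V$ and $\eta=\varepsilon_V|_{V_+}$. It shows that $\psi\Y=0$. Since $P=\langle\Y\rangle$, this contradicts $\psi\neq0$.
\end{proof}

\subsection{Main result}
\begin{theorem}\label{thm:tensor}
For $M,N\in\KL$ and $Z\in\cO(\W)$, composition with $H(\Y_{M,N})$ is a bijection
\[
\Hom_\W(H(M\boxtimes N),Z)\xrightarrow{\ \simeq\ }I\binom{Z}{H(M)\ H(N)}.
\]
The resulting isomorphisms $H(M)\boxtimes H(N)\simeq H(M\boxtimes N)$ make $H$ a braided tensor functor.
\end{theorem}
\begin{proof}
The map is injective by Proposition \ref{prop:surj}. To prove surjectivity, let $\mathcal Z$ be an intertwining operator of the given type.

Suppose first that $M$ and $N$ have Weyl flags, and put $P=M\boxtimes N$. Let $\widetilde Z\subset H(P)\oplus Z$ be the span of the coefficients of $(H(\Y_{M,N}),\mathcal Z)$. The projection $\widetilde Z\to H(P)$ is surjective by Proposition \ref{prop:surj}. By Lemma \ref{lem:miyamoto}, Proposition \ref{prop:flag} and \eqref{eq:free},
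\[
\dim\widetilde Z/C_1(\widetilde Z)\leq d_Md_N=\dim H(P)/C_1(H(P)).
\]
So the projection is bijective on $C_1$-quotients. Now \eqref{eq:bound} and \eqref{eq:free} give $\ch\widetilde Z\leq\ch H(P)$, and the projection is an isomorphism. Thus $\widetilde Z$ is the graph of the required map $H(P)\to Z$.

In general, write $M=P_1/K_1$ and $N=P_2/K_2$, where the $P_i$ have Weyl flags. By the universal property, $M\boxtimes N=(P_1\boxtimes P_2)/R$, where $R$ is spanned by the coefficients of $\Y_{P_1,P_2}$ on $K_1\otimes P_2$ and $P_1\otimes K_2$. The pullback of $\mathcal Z$ factors through a map $H(P_1\boxtimes P_2)\to Z$. This map kills $H(R)$, by Proposition \ref{prop:surj} applied to the finitely generated submodules of the $K_i$. Hence it descends to $H(M\boxtimes N)$.

In \cite{HLZ}, the unit, braiding and associativity isomorphisms are characterized by the module action, by skew-symmetry, and by the equality of products and iterates of the universal intertwining operators. Reduction preserves each of these, the last by Lemma \ref{lem:assoc}. So $H$ takes the constraints of $\KL$ to the corresponding constraints for $\W$-modules.
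\end{proof}

The proof constructs the tensor structure of \cite{HLZ} on the image of $H$ directly. In particular, no existence theorem for half-integer graded algebras is needed.

\section{Reduction of contragredient modules}

\subsection{A natural pairing}
\begin{lemma}\label{lem:phi}
There is a non-zero $\W$-module map $\varphi\colon H(V')\to\W'$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:char}(3), $H(V')_0$ is the trivial $\Gamma$-module and $H(V')_1\simeq\W_1\simeq\g^\natural$. The $\Gamma$-invariants in $\g^\natural$ are central, so they lie in $\h^\natural$, where $\sigma=-1$. They therefore vanish. Since $L_1$ commutes with the reductive group $\Gamma$, we get $L_1H(V')_1=0$. Now apply \eqref{eq:adj}.
\end{proof}

Fix $\varphi$. For $M\in\cO(V)$, let $\Y_M\in I\binom{V'}{M\,M'}$ correspond to the identity of $M$ under \eqref{eq:adj}. Then $\varphi H(\Y_M)$ corresponds to a natural map
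\[
\delta_M\colon H(M)\to H(M')',
\]
and $\delta_{V'}=\varphi$. Put $K(M)=\ker\delta_M$. This is a subfunctor of $H$, and by exactness $K(M_1)=K(M)\cap H(M_1)$ for $M_1\subset M$. We extend $K$ to ind-objects by taking unions.

The module $M'$ is the union of its submodules in $\KL$. By \eqref{eq:adj} and skew-symmetry, $u\in K(M)$ if and only if
\begin{equation}\label{eq:K}
\varphi H(\Y)(w,z)u=0\quad\text{for all }N\in\KL,\ \Y\in I\binom{V'}{N\ M},\ w\in H(N).
\end{equation}

\begin{lemma}\label{lem:ideal}
Let $N,M,P\in\KL$ and $\Y\in I\binom{P}{N\,M}$. For $w\in H(N)$ and $u\in K(M)$, all coefficients of $H(\Y)(w,z)u$ lie in $K(P)$.
\end{lemma}
\begin{proof}
Let $N_1\in\KL$, $\Y_1\in I\binom{V'}{N_1\,P}$ and $w_1\in H(N_1)$. By Lemma \ref{lem:miyamoto}, $\langle\Y_1\rangle\in\KL$. Theorem \ref{thm:huang} and Lemma \ref{lem:assoc} give $\Y^1\in I\binom{V'}{N_1\boxtimes N\ M}$ such that
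\[
\varphi H(\Y_1)(w_1,z_1)H(\Y)(w,z_2)u
=\varphi H(\Y^1)\bigl(H(\Y_{N_1,N})(w_1,z_1-z_2)w,z_2\bigr)u
\]
on an open set. The right side vanishes by \eqref{eq:K}. Hence every coefficient on the left vanishes, and \eqref{eq:K} for $P$ gives the assertion.
\end{proof}

\begin{proposition}\label{prop:K}
$K(\D)=0$.
\end{proposition}
\begin{proof}
We show that $K(\D)$ is an ideal of $H(\D)$. Let $E$, $T$ and $Y$ be the grading operator, translation operator and vertex operator of $\D$. Let $L_0,L_{-1}$ be the Sugawara operators of $V\subset\D$. Then $\Lambda=E-L_0$ and $T-L_{-1}$ are $V$-module endomorphisms, so their reductions preserve $K(\D)$. As $K(\D)$ is a $\W$-submodule, it is stable under the translation operator of $H(\D)$.

The operator $\Lambda$ is locally finite. Its generalized eigenspace $\D^{[r]}$ is a $V$-module with weights in $-r+\Z_{\geq0}$. Let $p_r$ be the projection onto $\D^{[r]}$. Any two vectors of $\D$ lie in a $\Lambda$-stable submodule $M\in\KL$. For $u,v\in M$, put
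\[
\Y_r(u,z)v=p_r\,z^{-\Lambda}Y(z^\Lambda u,z)z^\Lambda v
=z^{L_0}p_r\,Y(z^{-L_0}u,1)z^{-L_0}v .
\]
The first expression satisfies lower truncation and the Jacobi identity for $V$. The Jacobi identity gives
\[
[L_0,\Y_r(u,z)]=\Y_r(L_0u,z)+z\Y_r(L_{-1}u,z).
\]
Differentiating the second expression therefore yields the $L_{-1}$-derivative property. So $\Y_r$ is an intertwining operator of $V$-modules, and $\langle\Y_r\rangle\in\KL$ by Lemma \ref{lem:miyamoto}.

The identity $p_rY(u,z)v=z^\Lambda\Y_r(z^{-\Lambda}u,z)z^{-\Lambda}v$ passes to cohomology. By Lemma \ref{lem:ideal} and stability under $H(\Lambda)$, all modes of $H(\D)$ preserve $K(\D)$. Thus $K(\D)$ is an ideal.

If it is non-zero, Theorem \ref{thm:simple} gives $\one\in K(\D)\cap H(V)=K(V)$. Take for $\Y$ in \eqref{eq:K} the skew-symmetric transform of the action of $V$ on $V'$. Then $\varphi(e^{zL_{-1}}w)=0$ for all $w\in H(V')$, which contradicts $\varphi\neq0$.
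\end{proof}

\subsection{Main result}
\begin{theorem}\label{thm:dual}
The map $\delta_M$ is an isomorphism for every $M\in\cO(V)$. Hence $H(M')\simeq H(M)'$ naturally in $M$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:char}(2), the source and target of $\delta_M$ have the same character. Since $\V_\lambda\subset\D$, Proposition \ref{prop:K} shows that $\delta_{\V_\lambda}$ is injective, hence bijective. Both functors are exact, so $\delta_{\LL_\lambda}$ is surjective, hence bijective. Lemma \ref{lem:char}(1) now shows that $\delta_M$ is bijective in each weight.
\end{proof}

\begin{corollary}\label{cor:KW}
$H(L_\kappa(\g))$ is zero or the simple quotient of $\W$.
\end{corollary}
\begin{proof}
The module $L_\kappa(\g)=\LL_0$ is the image of a map $V\to V'$. So $H(\LL_0)$ is the image of a map $\W\to H(V')\simeq\W'$. Every such map is a multiple of the one that factors through the simple quotient of $\W$.
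\end{proof}

\section{Equivalence of categories}

\subsection{Full faithfulness}
\begin{proposition}\label{prop:faithful}
$H$ is faithful on $\KL$ if and only if $H(\LL_0)\neq0$.
\end{proposition}
\begin{proof}
Necessity is clear. Conversely, let $M\in\KL$ be non-zero, and choose a non-zero $N\subset M'$ in $\KL$. The corresponding $\Y\in I\binom{V'}{M\,N}$ is non-zero. So $\langle\Y\rangle$ contains $\LL_0$, which lies in every non-zero submodule of $V'$. Proposition \ref{prop:surj} gives $H(\Y)\neq0$, so $H(M)\neq0$. As $H$ is exact, it is faithful.
\end{proof}

By \cite[\S4]{A2}, $H(\LL_0)\neq0$ exactly when $f$ lies in the associated variety of $L_\kappa(\g)$. This variety is $\{0\}$ for $\kappa\in\Z_{\geq0}$.

\begin{proposition}\label{prop:ff}
$H$ is fully faithful on $\KL$ if and only if \eqref{star} holds.
\end{proposition}
\begin{proof}
Recall that $\varphi\colon H(V')\to\W'$ is an isomorphism. Suppose that $H$ is fully faithful. Since $H(\V_\nu)$ is finitely generated, a map $H(\V_\nu)\to H(V')$ lands in $H(N)$ for some $N\subset V'$ in $\KL$. It therefore comes from a map $\V_\nu\to V'$, which is zero for $\nu\neq0$.

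Conversely, assume \eqref{star}. We first show that $H(\LL_0)\neq0$. Suppose not, and let $N\subset V'$ be the largest submodule with $H(N)=0$. Then $\LL_0\subset N\neq V'$, so $V'/N$ has only positive weights. Hence it contains a non-zero quotient of some $\V_\nu$ with $\nu\neq0$. The reduction of this quotient is non-zero by maximality of $N$. This gives a non-zero map $H(\V_\nu)\to H(V'/N)\simeq\W'$, contrary to \eqref{star}.

Now consider
\[
\beta_P\colon\Hom_V(P,V')\to\Hom_\W(H(P),\W'),\qquad g\mapsto\varphi H(g).
\]
For $P=\V_\nu$ with $\nu\neq0$, both sides vanish. For $P=V$, the map is non-zero, and both sides are one-dimensional. Both sides are left exact in $P$ and turn direct sums into products. The left side is the dual of $P/\g[t^{-1}]P$, so it is exact on modules with Weyl flags. A diagram chase shows that $\beta_P$ is bijective for these modules. A presentation then shows this for all $P\in\KL$.

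For $M,N\in\KL$, by \eqref{eq:adj} and Theorem \ref{thm:tensor},
\begin{align*}
\Hom_V(M,N')&\simeq\Hom_V(M\boxtimes N,V'),\\
\Hom_\W(H(M),H(N)')&\simeq\Hom_\W(H(M\boxtimes N),\W').
\end{align*}
These isomorphisms identify $\beta_{M\boxtimes N}$ with $g\mapsto\delta_{N'}H(g)$, since on intertwining operators both maps are $\Y\mapsto\varphi H(\Y)$. By Theorem \ref{thm:dual}, $H$ is therefore bijective on $\Hom_V(M,N')$. The same holds for any $N\in\cO(V)$, by passing to the inverse limit over its submodules in $\KL$. Every object of $\KL$ has the form $N'$ for such an $N$.
\end{proof}

\begin{proposition}\label{prop:levels}
If $\nu\neq0$ and $\Hom_\W(H(\V_\nu),\W')\neq0$, then $m=2h_\nu$ is a positive integer, and $L(\nu)$ contains the simple $\mathfrak{sl}_2$-module of dimension $m+1$. In particular, $\ell\in\Sigma(\g,f)$.
\end{proposition}
\begin{proof}
Compose a non-zero map with evaluation at $\one\in\W$. This gives a non-zero functional $\psi$ on $H(\V_\nu)$, supported in weight zero. It kills $C_1(H(\V_\nu))$ and the image of $L_{-1}$, because $\W'$ has no negative weights.

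By Proposition \ref{prop:eps}, $\psi$ is a functional on $L(\nu)$ that kills $fL(\nu)$. As $L(\nu)_j$ has weight $h_\nu-j$, it is supported on $L(\nu)_j$ with $j=h_\nu$. The space $L(\nu)_j/fL(\nu)_{j+1}$ is non-zero only if $2j\in\Z_{\geq0}$ and the simple $\mathfrak{sl}_2$-module of dimension $2j+1$ occurs in $L(\nu)$. Finally, $h_\nu\neq0$ because $\nu\neq0$.
\end{proof}

In the definition of $\Sigma(\g,f)$ we have $m\leq2(\nu,x)$, and so
\[
\frac{(\nu,\nu+2\rho)}{m}\geq\frac{|\nu|}{2|x|}.
\]
Hence a bounded interval receives contributions from only finitely many pairs $(\nu,m)$. By \eqref{eq:adj}, condition \eqref{star} at a given level says that $L_1\colon H(\V_\nu)_1\to H(\V_\nu)_0$ is surjective for the finitely many $\nu$ allowed by Proposition \ref{prop:levels}.

\subsection{Simple modules}
\begin{lemma}\label{lem:selfdual}
If $Y\in\cO(\W)$ is simple, then $(Y')^\sigma\simeq Y^\gamma$ for some $\gamma\in Q$.
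\end{lemma}
\begin{proof}
Zhu's anti-involution $\tau(a)=e^{L_1}(-1)^{L_0}a$ \cite{Zhu} acts on the Zhu algebras of $\W$ and $C(V)$. It is defined on $C(V)$ because $L_1$ is locally nilpotent there, and it commutes with $d$. Let $J\subset U(\g_\Z,f)$ be the annihilator of the top space of $Y$. The top space of $(Y')^\sigma$ has annihilator $\tau_1J$, where $\tau_1=\sigma^{-1}\tau$.

We use the description in Theorem \ref{thm:zhu}. The map $\tau$ preserves $\mathrm{Cl}$. Since $L_1J^a=-2\kappa(x,a)\one$, it sends $a\in\g_j\subset U(\g_\Z)$ to $-(-1)^ja$. Thus $\tau_1$ preserves $\mathrm{Cl}$ and $U(\g_\Z)$. On $U(\g_\Z)$ it is, up to an inner automorphism, the anti-automorphism extending $-\vartheta$. This anti-automorphism preserves the annihilator of each simple highest weight module, as such a module carries a non-degenerate contravariant form. By Duflo's theorem, $\tau_1$ therefore preserves every primitive ideal $I$, and hence also $I_\dagger$.

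Theorem \ref{thm:losev} now gives $\tau_1J\supset\bigcap_{\gamma\in Q}\gamma J$. These are finitely many maximal ideals, so $\tau_1J$ is a $Q$-conjugate of $J$. The assertion follows because a simple module in $\cO(\W)$ is determined by the annihilator of its top space.
\end{proof}

\begin{proposition}\label{prop:sub}
Assume \eqref{star}. Then each $H(\LL_\lambda)$ is simple. For $M\in\KL$, every submodule of $H(M)$ is $H(N)$ for some submodule $N\subset M$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:ff}, $X=H(\LL_\lambda)$ is non-zero and $\operatorname{End}X=\C$. It is finitely generated, so it has a simple quotient $Y$. Theorem \ref{thm:dual} gives $(X')^\sigma\simeq X$. Also $X^\gamma\simeq X$ for $\gamma\in Q$, since $G$ acts on $\LL_\lambda$. By Lemma \ref{lem:selfdual},
\[
Y^\gamma\simeq(Y')^\sigma\hookrightarrow(X')^\sigma\simeq X^\gamma .
\]
So $Y$ embeds in $X$. The composite $X\to Y\to X$ is non-zero, hence invertible, and $X$ is simple.

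For the second assertion, it suffices to treat a submodule $X_1\subset H(M)$ generated by one homogeneous vector $v$, because $H$ commutes with sums of submodules. By Theorem \ref{thm:dual}, $H$ also commutes with intersections. So there is a smallest submodule $N\subset M$ with $v\in H(N)$. By minimality, $N$ is finitely generated.

Suppose that $X_1\neq H(N)$. Then $H(N)/X_1$ has a simple quotient. By Lemma \ref{lem:char}(1) and the first assertion, this quotient is some $H(\LL_\lambda)$. By fullness, the map $H(N)\to H(\LL_\lambda)$ is $H(g)$ for a non-zero $g\colon N\to\LL_\lambda$. Then $v\in H(\ker g)$, which contradicts the minimality of $N$.
\end{proof}

\subsection{Main result}
\begin{theorem}\label{thm:main}
Let $\g$ be simple, $f$ nilpotent and $\kappa\neq-h^\vee$. The functor $H_f\colon\KL^\kappa(\g)\to\KL_f^\kappa(\g)$ is an equivalence if and only if \eqref{star} holds. In that case it is an equivalence of braided tensor categories and sends simple modules to simple modules. Condition \eqref{star} holds whenever $\kappa+h^\vee\notin\Sigma(\g,f)$.
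\end{theorem}
\begin{proof}
By Proposition \ref{prop:ff}, condition \eqref{star} is necessary, and it implies that $H$ is fully faithful. Assume \eqref{star}. By Proposition \ref{prop:sub}, each object of $\KL_f^\kappa(\g)$ is $H(N)$ for some $N\in\cO(V)$. Being finitely generated, it equals $H(N_1)$ for a submodule $N_1\in\KL$ of $N$. Thus $H$ is an equivalence. The remaining assertions are Theorem \ref{thm:tensor} and Propositions \ref{prop:sub} and \ref{prop:levels}.
\end{proof}

\begin{example}\label{ex}
Let $f$ be a minimal nilpotent element. Then $H_f$ is an equivalence if and only if $(\kappa+1)\theta\notin P_+\setminus\{0\}$. The excluded levels are $\kappa\in-\frac12+\frac12\Z_{\geq0}$ in type $C_n$, $n\geq1$, and $\kappa\in\Z_{\geq0}$ in the other types.
\end{example}
\begin{proof}
Here $x=\theta^\vee/2$. The reduction of an affine Verma module is a Verma module \cite[Theorem 6.3]{KW}, and reduction is exact on the affine category $\cO$ \cite[Theorem 6.7.1]{A1}. So $H(\V_\nu)$ is a highest weight module, with $\h^\natural$-weight $\nu|_{\h^\natural}$ and lowest conformal weight $h_\nu-(\nu,x)$.

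The module $\W'$ has no negative weights, and each of its non-zero submodules contains the simple vacuum module. Hence a non-zero map $H(\V_\nu)\to\W'$ exists exactly when both of the above weights vanish. The first condition says that $\nu=n\theta$ for a scalar $n$. For $n\neq0$, the second reads $n(n+h^\vee-1)/\ell=n$, that is, $n=\kappa+1$.
\end{proof}

For $\g=\mathfrak{sl}_2$ and $f\neq0$, the excluded values of $\kappa+2$ are $\frac32,2,\frac52,\dots$. This is exactly the set $\Sigma(\mathfrak{sl}_2,f)$.

\begin{thebibliography}{KW2}
\bibitem[AFO]{AFO} M.~Aganagic, E.~Frenkel, A.~Okounkov, \emph{Quantum $q$-Langlands correspondence}, Trans. Moscow Math. Soc. 79 (2018).
\bibitem[A1]{A1} T.~Arakawa, \emph{Representation theory of superconformal algebras and the Kac--Roan--Wakimoto conjecture}, Duke Math. J. 130 (2005).
\bibitem[A2]{A2} T.~Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras}, Int. Math. Res. Not. (2015).
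\bibitem[A3]{A3} T.~Arakawa, \emph{Rationality of $W$-algebras: principal nilpotent cases}, Ann. of Math. 182 (2015).
\bibitem[A4]{A4} T.~Arakawa, \emph{Chiral algebras of class $\mathcal S$ and Moore--Tachikawa symplectic varieties}, arXiv:1811.01577.
\bibitem[ACF]{ACF} T.~Arakawa, T.~Creutzig, B.~Feigin, \emph{Urod algebras and translation of $W$-algebras}, Forum Math. Sigma 10 (2022).
\bibitem[AE]{AE} T.~Arakawa, J.~van Ekeren, \emph{Rationality and fusion rules of exceptional $W$-algebras}, J. Eur. Math. Soc. 25 (2023).
\bibitem[AL]{AL} T.~Arakawa, Hao Li, \emph{The Aganagic--Frenkel--Okounkov conjecture at irrational levels}, arXiv:2612.23968.
\bibitem[AG]{AG} S.~Arkhipov, D.~Gaitsgory, \emph{Differential operators on the loop group via chiral algebras}, Int. Math. Res. Not. (2002).
\bibitem[CDN]{CDN} T.~Creutzig, G.~Dhillon, S.~Nakatsuka, \emph{The Kazhdan--Lusztig category of $\W$-algebras of simply-laced Lie algebras at irrational levels}, arXiv:2603.04667.
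\bibitem[FBZ]{FBZ} E.~Frenkel, D.~Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., AMS, 2004.
\bibitem[Ge]{Ge} N.~Genra, \emph{Twisted Zhu algebras}, arXiv:2409.09656.
\bibitem[H]{H} Y.-Z.~Huang, \emph{$C_1$-cofiniteness and vertex tensor categories}, preprint, 2025.
\bibitem[HLZ]{HLZ} Y.-Z.~Huang, J.~Lepowsky, L.~Zhang, \emph{Logarithmic tensor category theory I--VIII}, 2010--2014.
\bibitem[KRW]{KRW} V.~Kac, S.-S.~Roan, M.~Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. 241 (2003).
\bibitem[KW]{KW} V.~Kac, M.~Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. 185 (2004).
\bibitem[KW2]{KW2} V.~Kac, M.~Wakimoto, \emph{On rationality of $W$-algebras}, Transform. Groups 13 (2008).
\bibitem[KL]{KL} D.~Kazhdan, G.~Lusztig, \emph{Tensor structures arising from affine Lie algebras I--IV}, J. Amer. Math. Soc. 6 (1993) and 7 (1994).
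\bibitem[Li1]{Li1} Haisheng Li, \emph{Symmetric invariant bilinear forms on vertex operator algebras}, J. Pure Appl. Algebra 96 (1994).
\bibitem[Li2]{Li2} Haisheng Li, \emph{Abelianizing vertex algebras}, Comm. Math. Phys. 259 (2005).
\bibitem[Lo1]{Lo1} I.~Losev, \emph{Quantized symplectic actions and $W$-algebras}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Lo2]{Lo2} I.~Losev, \emph{Finite-dimensional representations of $W$-algebras}, Duke Math. J. 159 (2011).
\bibitem[MY]{MY} R.~McRae, J.~Yang, \emph{The non-semisimple Kazhdan--Lusztig category for affine $\mathfrak{sl}_2$ at admissible levels}, Proc. Lond. Math. Soc. (2025).
\bibitem[Mi]{Mi} M.~Miyamoto, \emph{$C_1$-cofiniteness and fusion products for vertex operator algebras}, in Conformal Field Theories and Tensor Categories, Springer, 2014.
\bibitem[SYZ]{SYZ} P.~Shan, W.~Yan, Q.~Zhao, \emph{Associated varieties of simple affine vertex algebras at rational levels}, arXiv:2606.08990.
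\bibitem[X]{X} S.~Xu, \emph{Exactness and Drinfeld--Sokolov realization of the McRae--Yang tensor functors}, arXiv:2608.13869.
\bibitem[Zhu]{Zhu} Y.~Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. 9 (1996).
\end{thebibliography}

\end{document}
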